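\documentclass{amsart}
\usepackage{amsfonts, amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\mirr}{m_{\mathrm{irr}}}
\newcommand{\mbar}{m_{\mathrm{Bar}}}
\DeclareMathOperator{\trace}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}

\begin{document}

\title{The Bartnik Mass of a Rotating Apparent Horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{83C40 (Primary) 83C57, 83C05, 53C21 (Secondary)}

\begin{abstract}
We consider the spacetime Bartnik mass of a marginally trapped sphere, with no assumption of symmetry or slow rotation.
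We prove that every strictly stable such sphere bounds a smooth, asymptotically flat \emph{vacuum} initial data set, foliated by untrapped spheres, whose mass is any prescribed number above the irreducible mass.
The same holds for marginally stable spheres whose second null expansion has no zeros, while unstable spheres have no admissible extension.
Combined with the recently announced spacetime Penrose inequality, this shows that the Bartnik mass of these horizons, including all Kerr horizons, is their irreducible mass.
The extensions are built along null cones, whose Bondi energy we measure by a change of geodesic foliation, following Alexakis and Shao.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper studies the least total mass of an isolated system that contains a given apparent horizon.
This is the quasi-local mass of the horizon in the sense of Bartnik \cite{bartnik}.
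A standard requirement on a quasi-local mass is that on a horizon $S$ it should equal the irreducible mass
\[ \mirr = \sqrt{|S| / 16\pi} \text{;} \]
see \cite[Sect. 4.3]{szabados}.
For time-symmetric data, Mantoulidis and Schoen \cite{ms} proved that Bartnik's mass has this property.
Our aim is to treat general horizons.
The answer is less evident here, since the stationary extension of a rotating Kerr horizon has mass strictly greater than $\mirr$.

We show that the rotational energy can be removed, up to an arbitrarily small remainder, by changing the exterior.
No closeness to a known solution is assumed.
No matter is needed either: although Bartnik's definition allows any source obeying the dominant energy condition, our extensions solve the vacuum constraints.

To compute Bondi energies, we use a device of Alexakis and Shao \cite{as}.
A null cone carries one geodesic foliation for each function on the sphere, called a \emph{distortion function}.
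These functions act conformally on the distant cuts, so uniformization provides round cuts on which the energy can be read off.
In \cite{as}, this serves to measure the energy of a given cone.
Here we design cones of small energy, measure it in the same way, and then convert these cones into Cauchy data.

\subsection{Main Quantities}

\subsubsection{Bartnik Data}

Let $S \simeq \Sph^2$ be a spacelike sphere in a four-dimensional spacetime $(M, \g)$, with induced metric $\gamma$ and Gauss curvature $K$.
Let $L$ and $\ul{L}$ be outgoing and ingoing future null normals, with $\g(L, \ul{L}) = -2$.
For $X, Y$ tangent to $S$, set
\[ \chi(X, Y) = \g(D_X L, Y) \text{,} \quad \ul{\chi}(X, Y) = \g(D_X \ul{L}, Y) \text{,} \quad \zeta(X) = \tfrac{1}{2} \g(D_X L, \ul{L}) \text{.} \]
The future and past outward expansions are
\[ \theta = \trace \chi \text{,} \qquad h = - \trace \ul{\chi} \text{.} \]
Replacing $L$ by $e^f L$ has the effect
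\begin{equation} \label{boost} (\gamma, \zeta, \theta, h) \mapsto (\gamma, \zeta - df, e^f \theta, e^{-f} h) \text{.} \end{equation}
By \emph{Bartnik data} we mean a smooth quadruple $\mc{B} = (\gamma, \zeta, \theta, h)$ on $\Sph^2$, up to the boosts \eqref{boost}.
Reversing time replaces $\mc{B}$ by $(\gamma, -\zeta, h, \theta)$.

We call $S$ \emph{untrapped} if $\theta > 0$ and $h > 0$.
We call $\mc{B}$ \emph{horizon data} if one expansion vanishes identically and the other is nonnegative.
The rotation of the horizon is recorded by $d\zeta$, on which we impose no smallness.

\subsubsection{Stability}

Define
\[ \mc{W}(\gamma, \zeta) = K + \dv \zeta - |\zeta|^2 \text{,} \qquad \mc{L}_\zeta = -\Delta + 2 \zeta \cdot \nabla + \mc{W}(\gamma, \zeta) \text{.} \]
The operator $\mc{L}_\zeta$ has a real, simple principal eigenvalue $\lambda$, with a positive eigenfunction \cite{ams}.
Its adjoint is $\mc{L}_{-\zeta}$, and $\mc{L}_{\zeta - df} = e^{-f} \mc{L}_\zeta e^f$.
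Thus $\lambda$ is invariant under boosts and time reversal, and
\begin{equation} \label{W.boost} \mc{W}(\gamma, \zeta - df) = e^{-f} \mc{L}_\zeta (e^f) \text{.} \end{equation}
In particular, $\lambda > 0$ if and only if some boost makes $\mc{W}$ everywhere positive, and $\lambda = 0$ if and only if some boost makes $\mc{W}$ vanish.

\subsubsection{The Bartnik Mass}

An \emph{extension} of $\mc{B}$ is a smooth, one-ended, asymptotically flat initial data set that obeys the dominant energy condition and whose boundary $S$ carries the data $\mc{B}$.
It is \emph{admissible} if:
\begin{itemize}
\item No surface enclosing $S$ has smaller area than $S$.
\item No surface in the interior that encloses $S$ has $\theta \leq 0$ everywhere, or $h \leq 0$ everywhere.
\end{itemize}
The \emph{Bartnik mass} $\mbar(\mc{B})$ is the infimum of the ADM masses of admissible extensions.
Variants of this definition are surveyed in \cite{mccormick}.
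We impose both of the usual nondegeneracy conditions, so our upper bounds remain true if either is dropped.

\subsubsection{The Bondi Energy}

The Hawking mass of a sphere of area $4 \pi r^2$ is
\[ m_{\rm H} = \frac{r}{2} \left( 1 - \frac{1}{16 \pi} \int \theta h \, dV_\gamma \right) \text{.} \]
As in \cite{as}, the Bondi energy of an infinite null cone is the limit of $m_{\rm H}$ along a family of asymptotically round cuts.

\subsection{The Results}

\subsubsection{Earlier Work}

The closest result is that of \cite{ms}.
It treats $\zeta = 0$, $\theta = h = 0$, and $\lambda > 0$, and produces time-symmetric extensions of nonnegative scalar curvature with mass arbitrarily near $\mirr$.
The matching lower bound is the Riemannian Penrose inequality \cite{bray, hi}.
The construction has been carried over to $\lambda = 0$ in \cite{chau_martens}, to higher dimensions in \cite{cp_miao}, and to constant mean curvature boundaries in \cite{ccmm}.

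Outside time symmetry, Huang and Lee \cite{huang_lee} studied the structure of minimizers.
Andersson, Khuri, Mars, and Simon \cite{akms} proved positivity and monotonicity of a mass of Bartnik type for black holes.
Fill-ins and the associated inner mass are considered in \cite{ekm}.
We know of no earlier sharp upper bound for a horizon with $d\zeta \neq 0$.

Our method is related to characteristic gluing \cite{acr, cr}, and to its large-data forms in \cite{ku, czimek}, which glue to Kerr horizons in order to form black holes.
The present problem has two different constraints.
The geometry of $S$ is arbitrary, and it must be undone with almost no gain in area, through untrapped spheres.

\subsubsection{The Main Theorem}

\begin{theorem} \label{thm.main}
Let $\mc{B}$ be horizon data.
\begin{enumerate}
\item Suppose that $\lambda > 0$, or that $\lambda = 0$ and $\theta + h > 0$ everywhere.
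Then, for every $m > \mirr$ and $a \in \R$, there is a smooth vacuum extension of $\mc{B}$ on $[0, \infty) \times \Sph^2$ such that:
\begin{itemize}
\item Outside a compact set, it is a Boyer--Lindquist slice of the Kerr metric with parameters $(m, a)$.
\item Each sphere $\{ t \} \times \Sph^2$, $t > 0$, is untrapped.
\end{itemize}
This extension is admissible, and hence $\mbar(\mc{B}) \leq \mirr$.

\item If $\lambda < 0$, then $\mc{B}$ has no admissible extension.
\end{enumerate}
\end{theorem}

The reverse inequality is the spacetime Penrose inequality, of which a proof is given in the recent preprint \cite{openai}.
It states that a smooth, one-ended, asymptotically flat data set, obeying the dominant energy condition and having $\theta \leq 0$ on its boundary, has ADM mass at least $\sqrt{A / 16\pi}$.
Here $A$ is the infimum of the areas of enclosing surfaces.
We understand asymptotic flatness with the decay required there.
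For an admissible extension, $A = |S|$.
Reversing time if necessary, we obtain:

\begin{corollary} \label{cor.main}
Given the inequality of \cite{openai}, all data as in part (1) of Theorem \ref{thm.main} satisfy $\mbar(\mc{B}) = \mirr$.
\end{corollary}

Nothing else in this paper depends on \cite{openai}.
Theorem \ref{thm.main} will be deduced from the following result, in which a whole vacuum region is extended smoothly, as in Bartnik's original definition.

\begin{theorem} \label{thm.region}
Let $\Omega$ be a spacelike hypersurface in a smooth vacuum spacetime, whose boundary is an untrapped sphere $S$ with $\lambda > 0$.
Let $m > \sqrt{|S| / 16\pi}$ and $a \in \R$.
Then the initial data on $\Omega$ extend to smooth vacuum data on $\Omega \cup ([0, \infty) \times \Sph^2)$, with the two properties listed in part (1) of Theorem \ref{thm.main}.
\end{theorem}

We also obtain a counterpart at null infinity.

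\begin{theorem} \label{thm.bondi}
Let $\mc{B}$ satisfy $\theta > 0$, $h \geq 0$, and $\lambda > 0$, and let $m > \sqrt{|S| / 16\pi}$.
There is a smooth, future complete, outgoing vacuum null cone that starts from $\mc{B}$, is foliated by untrapped spheres beyond $S$, and has Bondi energy less than $m$.
\end{theorem}

\begin{remark}
On the event horizon of Kerr with parameters $|a_0| \leq M_0$, the spheres of constant advanced time have $\theta = 0$ and $h > 0$.
By stationarity and \eqref{eq.h} below, $2 \mc{W}$ equals $h$ times the surface gravity.
Hence Theorem \ref{thm.main} applies for all spins, and
\[ \mbar^2 \leq \tfrac{1}{2} M_0 \Big( M_0 + \sqrt{M_0^2 - a_0^2} \Big) \text{.} \]
So a rotating Kerr exterior never realizes the Bartnik mass of its horizon.
In the extremal case, the mass can be lowered by a factor arbitrarily close to $\sqrt{2}$.
\end{remark}

\begin{remark}
For horizon data with $\theta + h > 0$, Theorem \ref{thm.main} is a complete characterization: an admissible extension exists if and only if $\lambda \geq 0$, and it can then be taken vacuum.
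The one case that we leave open is that in which $\lambda = 0$ and both expansions vanish at some point.
\end{remark}

\begin{remark}
After reversing time, Theorem \ref{thm.bondi} with $h = 0$ is in the setting of the null Penrose inequality; see \cite{alexakis, mars_soria, roesch, sauter}.
It shows that this inequality cannot be improved by any term that depends on the shape or the rotation of a strictly stable horizon.
\end{remark}

\subsection{Ideas of the Proof}

\subsubsection{Uniformization}

Along an outgoing vacuum null cone, $h$ stays positive as long as $\mc{W}$ does.
The density $\mc{W} \, dV_\gamma$ is jointly concave in the torsion and the conformal factor of the metric.
Uniformization therefore gives a path from $(\gamma, \zeta)$ to a round sphere without torsion, along which $\mc{W} > 0$.
For $\zeta = 0$, this is the path used in \cite{ms}.

\subsubsection{Reversible Evolution}

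In vacuum the torsion is not free, since it is transported by the shear.
However, a small loop of metrics changes $\zeta$ at second order, and many such loops allow us to follow any prescribed path.
This is the familiar way of realizing Lie brackets by oscillating controls \cite{sussmann_liu}.

The loops carry a large amount of shear, which would normally force the area to grow.
We give the null generators a much larger acceleration and solve the Raychaudhuri equation backwards.
The expansion is then small, and the area hardly changes.
The physical models are Christodoulou's reversible transformations \cite{christodoulou} and the slowly evolving horizons of Hawking and Hartle \cite{hawking_hartle}.

\subsubsection{Changes of Foliation}

Solving backwards leaves a mismatch in the expansion at the initial sphere, which we absorb in a distortion function.
At the final sphere, a large constant distortion suppresses all transverse derivatives of the metric; this is the red-shift effect.
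Related uses of backward integration and constant boosts appear in \cite{ku}.
The rest of the cone is then close to a Schwarzschild cone to every order.
A further distortion makes its cuts exactly round and yields the Bondi energy.
Finally, we tilt the cone into a spacelike hypersurface and attach a Kerr end by the gluing theorem of \cite{mot}.

\section{Preliminaries}

Throughout, $O(\cdot)$ denotes a bound in $C^k(\Sph^2)$ for each $k$, uniformly in the evolution parameter.
Convergence is in $C^\infty$ on compact sets.

\subsection{Null Data}

Let $C = I \times \Sph^2$ be an outgoing null hypersurface, with generator $L = \partial_v$ and $D_L L = \kappa L$.
On tensors, $\partial_v$ denotes the Lie derivative, so $\chi = \frac{1}{2} \partial_v \gamma$.
The trace-free part of $\chi$ is denoted $\hat{\chi}$.
In vacuum, the null structure equations give
\begin{align}
\label{eq.theta} \partial_v \theta &= \kappa \theta - \tfrac{1}{2} \theta^2 - |\hat{\chi}|^2 \text{,} \\
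\label{eq.zeta} \partial_v \zeta + \theta \zeta &= \dv \hat{\chi} - \tfrac{1}{2} d\theta - d\kappa \text{,} \\
\label{eq.h} \partial_v h + (\kappa + \theta) h &= 2 \mc{W}(\gamma, \zeta) \text{.}
\end{align}
We call a smooth solution $(\gamma, \kappa, \zeta, h)$ \emph{vacuum null data}.

The function $\kappa$ and the conformal classes of $\gamma$ are free.
Indeed, write $\gamma = \Phi^2 \bar{\gamma}$, where $\bar{\gamma}$ has an area form independent of $v$.
Then
\[ \theta = 2 \partial_v \log \Phi \text{,} \qquad \hat{\chi} = \tfrac{1}{2} \Phi^2 \partial_v \bar{\gamma} \text{,} \qquad |\hat{\chi}|^2 = \tfrac{1}{4} |\partial_v \bar{\gamma}|^2_{\bar{\gamma}} \text{,} \]
and \eqref{eq.theta}--\eqref{eq.h} are successive ordinary differential equations along the generators.
We will often use the following consequence of \eqref{eq.h}:
\begin{equation} \label{h.positive} \text{If $\mc{W} > 0$ on $C$ and $h \geq 0$ initially, then $h > 0$ at all later times.} \end{equation}

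\subsection{The Characteristic Problem}

Let $\varrho$ be the affine parameter of the null geodesics that leave $C$ with velocity $-\frac{1}{2} \ul{L}$.
In the resulting Gaussian null coordinates,
\begin{equation} \label{gaussian} \g = 2 \, dv \, d\varrho + F \, dv^2 + 2 b_A \, dx^A dv + \gamma_{AB} \, dx^A dx^B \text{.} \end{equation}
The side $\varrho > 0$ lies to the past of $C$.
On $C$, we have $F = 0$, $b = 0$, $\partial_\varrho F = -2\kappa$, and $\partial_\varrho b = 2 \zeta$.
We write $\gamma^{(j)} = \partial_\varrho^j \gamma |_C$, so that $\trace \gamma^{(1)} = h$.

\begin{lemma} \label{lem.taylor}
The Taylor series along $C$ of a vacuum metric \eqref{gaussian} is determined by the null data and by the trace-free parts $\hat{\gamma}^{(j)}$, $j \geq 1$, on one section.
It is computed from these by a triangular system of linear transport equations and algebraic relations, and it depends continuously on them.
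\end{lemma}

Given vacuum null data and any $\hat{\gamma}^{(j)}$ on one section, we call the solution of this system a \emph{vacuum series}.
We use the theorems of Rendall \cite{rendall} and Luk \cite{luk} in the following form.

\begin{theorem} \label{thm.civp}
Let $I$ be a compact interval.
\begin{enumerate}
\item Every vacuum series on $I \times \Sph^2$ is the Taylor series of a smooth vacuum metric \eqref{gaussian} on $\{ v \in I, \ 0 \leq \varrho \leq \varrho_0 \}$, for some $\varrho_0 > 0$.

\item Consider a sequence of vacuum series, whose intervals may vary but have a common final segment $I'$.
Suppose that on $I'$ they converge to the series of a spherically symmetric outgoing cone in a Schwarzschild exterior.
Then, given $\varrho_1$, the metrics in (1) can be chosen so that they eventually extend to $\{ v \in I', \ 0 \leq \varrho \leq \varrho_1 \}$ and converge there to the Schwarzschild metric.
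\end{enumerate}
\end{theorem}

Both statements are standard; see Appendix \ref{app.civp}.

\subsection{Changes of Foliation}

Suppose $\kappa = 0$ near a section $S_* = \{ v = 0 \}$.
Following \cite{as}, a distortion function $f$ on $\Sph^2$ defines the generator $e^f L$ and the affine parameter $e^{-f} v$.
The next lemma lets us make such a change in the middle of a cone.

\begin{lemma} \label{lem.distortion}
Suppose that $S_*$ is untrapped.
There is a smooth foliation of $C$ that agrees with the original one before a thin layer $\{ -\eta \leq v \leq 0 \}$, is untrapped in this layer, and is the geodesic foliation of $e^f L$ near $S_*$.
On $S_*$, the data change by \eqref{boost}, and $\gamma^{(j)}$ is replaced by $e^{-jf} \gamma^{(j)}$.
\end{lemma}

\begin{proof}
Choose a cutoff $\beta$, equal to $0$ on $(-\infty, -1]$ and to $1$ on a neighborhood of $[0, \infty)$, with $|w \beta'(w)| \sup |f| < 1$ for all $w$.
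Define $v'$ by $v = v' \exp ( f \beta(v' / \eta) )$.
Then $\partial v / \partial v' > 0$.
The leaves with $-\eta \leq v' \leq 0$ are graphs of size $O(\eta)$ over $S_*$, so they are untrapped for small $\eta$.
Finally, the null hypersurface that leaves $S_*$ along $-\ul{L}$ is unchanged, and its affine parameter becomes $e^f \varrho$.
\end{proof}

\subsection{Gluing at Large Distance}

Let $A_r = \{ r < |x| < 2r \} \subset \R^3$, and let $e$ be the Euclidean metric.
For data $(g, k)$ on $A_r$, let $(\mathbf{E}, \mathbf{P}, \mathbf{C}, \mathbf{J})$ be the ADM flux integrals for energy, momentum, center of mass, and angular momentum, averaged over the spheres in $A_r$ as in \cite{mot}.
They are linear in $(g - e, k)$, and $\mathbf{E} = 8 \pi m$ for the linearized Schwarzschild metric.
Write $\| (g, k) \|$ for the $H^4 \times H^3$-norm of $(g - e, k)$.

The following is a special case of \cite[Thm. 1.7]{mot}, with the persistence of regularity recorded after it.
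It refines the obstruction-free gluing of \cite{cr}.

\begin{theorem} \label{thm.mot}
There are constants $c_*, C_* > 0$ with the following property.
Let $(g_{\rm in}, k_{\rm in})$ and $(g_{\rm out}, k_{\rm out})$ be smooth vacuum data on the closures of $A_1$ and $A_{32}$.
Suppose the differences, outer minus inner, of their charges satisfy $0 < \Delta \mathbf{E} < c_*$ and
\[ |\Delta \mathbf{P}| + |\Delta \mathbf{C}| + |\Delta \mathbf{J}| + \| (g_{\rm in}, k_{\rm in}) \|^2 + \| (g_{\rm out}, k_{\rm out}) \|^2 < c_* \Delta \mathbf{E} \text{.} \]
Then both extend to the same smooth vacuum data $(g, k)$ on $\{ 1 < |x| < 64 \}$, with $\| (g, k) \|^2 < C_* \Delta \mathbf{E}$.
\end{theorem}

\subsection{Strategy of the Proof}

The main component is the construction of the cones.

\begin{lemma} \label{lem.cones}
Consider a vacuum series on a short interval $[0, v_1]$, whose initial section $S$ has $\theta > 0$, $h \geq 0$, and $\lambda > 0$.
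Let $m > \sqrt{|S| / 16\pi}$.
There exist $m_0 \in (0, m)$ and a sequence of vacuum series on $[0, \infty) \times \Sph^2$ such that:
\begin{enumerate}
\item Each agrees with the given one near $S$, up to a change of foliation fixing $S$.

\item All sections with $v > 0$ are untrapped.

\item On a final half-line, parametrized by $r = v + \mathrm{const} \in [2 m_0, \infty)$, we have
\[ \kappa = 0 \text{,} \qquad \gamma = r^2 \Phi_n^2 \mathring{\gamma} \text{,} \]
where $\mathring{\gamma}$ is a unit round metric and the functions $\Phi_n$ on $\Sph^2$ tend to $1$.

\item On compact $r$-intervals, the series converge to that of a spherically symmetric outgoing cone in the Schwarzschild spacetime of mass $m_0$.
\end{enumerate}
\end{lemma}

This is proved in Section \ref{sect.cones}.
In Section \ref{sect.infinity}, we derive Theorems \ref{thm.region} and \ref{thm.bondi} from it.
The second component, proved in Section \ref{sect.horizon}, moves us off the horizon.

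\begin{lemma} \label{lem.collar}
Let $\mc{B}$ be as in part (1) of Theorem \ref{thm.main}.
In some smooth vacuum spacetime, there is a spacelike hypersurface foliated by spheres $S_t$, $0 \leq t \leq t_0$, moving outwards, such that $S_0$ carries $\mc{B}$, and each $S_t$ with $t > 0$ is untrapped and has $\lambda > 0$.
\end{lemma}

\subsubsection{Proof of Theorem \ref{thm.main}}

For part (1), choose $t > 0$ so small that $|S_t| < 16 \pi m^2$, and apply Theorem \ref{thm.region} to the collar between $S_0$ and $S_t$.
The two foliations can be joined smoothly near $S_t$, as in the proof of Lemma \ref{lem.distortion}.

To check admissibility, let $n$ be the future unit normal of the slice and $\nu$ the outward unit normal of the leaves, and take $L = n + \nu$, $\ul{L} = n - \nu$.
Then $\dv \nu = \frac{1}{2} (\theta + h) > 0$ in the interior, so the divergence theorem shows that enclosing surfaces have area at least $|S|$.
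Moreover, an enclosing surface in the interior touches the outermost leaf that it meets from the inside.
At a point of contact, both its expansions are at least those of the leaf, and so are positive.

For part (2), we may assume $h = 0$.
In any extension, the variation of $h$ in the direction $\psi \nu$ is
\[ \mc{L}_\zeta \psi - \left( \tfrac{1}{2} |\ul{\chi}|^2 + \mathbf{G}(\ul{L}, n) \right) \psi \text{,} \]
where $\mathbf{G}$ is the Einstein tensor \cite{ams}.
Let $\psi$ be the principal eigenfunction.
If $\lambda < 0$, the dominant energy condition makes this variation negative.
Hence nearby enclosing surfaces have $h < 0$, and the extension is not admissible. \qed

\section{Construction of the Null Cones} \label{sect.cones}

In this section, we prove Lemma \ref{lem.cones}.
We first solve the limiting problem in which the area form does not change at all, and then perturb it to a solution of \eqref{eq.theta}--\eqref{eq.h}.

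\subsection{The Uniformizing Path}

Fix $(\gamma_1, \zeta_1)$ with $\mc{W}(\gamma_1, \zeta_1) > 0$ and area $4 \pi r_0^2$.

\begin{lemma} \label{lem.path}
There is a smooth path $(\gamma_t^0, \zeta_t^0)$, $t \in [0, 1]$, constant near its endpoints, with $\mc{W} > 0$ and with area form independent of $t$.
It joins $(\gamma_1, \zeta_1)$ to $(r_0^2 \mathring{\gamma}, 0)$, for some unit round metric $\mathring{\gamma}$.
\end{lemma}

\begin{proof}
By uniformization, $\gamma_1 = e^{2w} \gamma_\circ$, with $\gamma_\circ$ a unit round metric.
For $s \in [0, 1]$, consider $(c_s^2 e^{2sw} \gamma_\circ, s \zeta_1)$, where the constant $c_s$ keeps the area equal to $4 \pi r_0^2$.
The densities $\dv \zeta \, dV_\gamma$ and $|\zeta|^2 dV_\gamma$ are conformally invariant.
Thus, with all operators taken with respect to $\gamma_\circ$,
\begin{align*}
\mc{W} \, dV_\gamma &= \left( 1 - s \Delta w + s \dv \zeta_1 - s^2 |\zeta_1|^2 \right) dV_{\gamma_\circ} \\
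&= s \, \mc{W}(\gamma_1, \zeta_1) \, dV_{\gamma_1} + (1 - s) \left( 1 + s |\zeta_1|^2 \right) dV_{\gamma_\circ} > 0 \text{.}
\end{align*}
By Moser's theorem \cite{moser}, a smooth family of diffeomorphisms, equal to the identity at $s = 1$, pulls all the area forms back to $dV_{\gamma_1}$.
We apply it to both the metrics and the $1$-forms, and we reparametrize.
\end{proof}

\subsection{Transport of the Torsion}

We next impose \eqref{eq.zeta} with $\theta = 0$.

For any metric on $\Sph^2$, there are trace-free self-adjoint endomorphisms $e_1, \dots, e_6$ of the tangent bundle, depending smoothly on the metric, such that
\begin{equation} \label{frames} \sum_l |e_l|^2 = 1 \text{.} \end{equation}
For instance, let $x^1, x^2, x^3$ be the standard coordinate functions on $\Sph^2$, and divide the trace-free parts of the tensors $\sym (dx^i \otimes dx^j)$ by a common positive function.

\begin{lemma} \label{lem.loops}
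For small $\epsilon > 0$, there is a smooth path $(\bar{\gamma}_t, \bar{\zeta}_t)$ starting at $(\gamma_1, \zeta_1)$, constant near its endpoints, with $\mc{W} > 0$ and with area form independent of $t$, such that
\begin{equation} \label{kinematic} \partial_t \bar{\zeta} = \tfrac{1}{2} \dv_{\bar{\gamma}} \partial_t \bar{\gamma} - dq \text{.} \end{equation}
Here $q$ is a smooth function supported in $(0, 1) \times \Sph^2$.
At $t = 1$, we have $\bar{\gamma} = r_0^2 \mathring{\gamma}$ and $\bar{\zeta} = O(\epsilon)$.
\end{lemma}

\begin{proof}
Write the defect of the path in Lemma \ref{lem.path} as
\[ \partial_t \zeta^0 - \tfrac{1}{2} \dv \partial_t \gamma^0 = \sum_{i = 1}^3 J_i \, dx^i \text{,} \]
where the smooth functions $J_i$ are supported in $(0, 1) \times \Sph^2$.
Choose a constant $N > \max |J_i|$, and a cutoff $\beta \in C^\infty_c(0, 1)$ equal to $1$ on the supports of the $J_i$.
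Choose distinct positive integers $n_{il}$, for $i \leq 3$ and $l \leq 6$.
With $e_l$ as in \eqref{frames} for $\gamma^0_t$, set
\[ U(t, \tau) = \sum_{i, l} a_{il} \left( \cos n_{il} \tau + x^i \sin n_{il} \tau \right) e_l \text{,} \qquad a_{il} = \beta \sqrt{ \frac{8 (J_i + N)}{n_{il}} } \text{.} \]
Define
\[ \bar{\gamma}_t = \gamma^0_t \big( e^{\epsilon U(t, t / \epsilon^2)} \cdot, \cdot \big) \text{,} \qquad q = N \beta^2 (x^1 + x^2 + x^3) \text{,} \]
and let $\bar{\zeta}$ solve \eqref{kinematic} with initial value $\zeta_1$.
Since $U$ is trace-free, $\bar{\gamma}$ and $\gamma^0$ have the same area form.
Also, $\bar{\gamma} = \gamma^0 + O(\epsilon)$, with equality near the endpoints.
Because $\mc{W} > 0$ is an open condition, it remains only to show that $\bar{\zeta} = \zeta^0 + O(\epsilon)$.

Let $\nabla$ be the connection of $\gamma^0$, and let $P = \bar{\gamma}^{-1} \partial_t \bar{\gamma}$.
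The equality of the area forms gives
\[ (\dv_{\bar{\gamma}} \partial_t \bar{\gamma})_A = \nabla_B P^B{}_A - \tfrac{1}{2} \trace \left( P \, \bar{\gamma}^{-1} \nabla_A \bar{\gamma} \right) \text{.} \]
Writing $U_\tau = \partial_\tau U$ and expanding the exponential, we find
\begin{align*}
P &= (\gamma^0)^{-1} \partial_t \gamma^0 + \epsilon^{-1} U_\tau + \tfrac{1}{2} [U_\tau, U] + O(\epsilon) \text{,} \\
\bar{\gamma}^{-1} \nabla \bar{\gamma} &= \epsilon \nabla U + O(\epsilon^2) \text{.}
\end{align*}
Therefore,
\begin{equation} \label{expansion}
\begin{split}
\tfrac{1}{2} \dv_{\bar{\gamma}} \partial_t \bar{\gamma} &= \tfrac{1}{2} \dv \partial_t \gamma^0 + \tfrac{1}{2} \epsilon^{-1} \dv U_\tau \\
&\qquad + \tfrac{1}{4} \dv [U_\tau, U] - \tfrac{1}{4} \trace (U_\tau \nabla U) + O(\epsilon) \text{.}
\end{split}
\end{equation}

We now average over $\tau \in [0, 2\pi]$.
The mean of $U_\tau$ is zero.
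Products of summands with different frequencies have mean zero, and each summand of $U$ commutes with its own $\tau$-derivative.
So $[U_\tau, U]$ has mean zero as well.
For a single summand $u e_l$, with $u = a_{il} (\cos n_{il} \tau + x^i \sin n_{il} \tau)$,
\[ \trace \big( u_\tau e_l \nabla (u e_l) \big) = |e_l|^2 u_\tau \, du + \tfrac{1}{2} u u_\tau \, d |e_l|^2 \text{.} \]
The mean of $u u_\tau$ is zero, and that of $u_\tau \, du$ is $-\frac{1}{2} n_{il} a_{il}^2 \, dx^i$.
By \eqref{frames}, the mean of $-\frac{1}{4} \trace (U_\tau \nabla U)$ is thus
\[ \sum_i \beta^2 (J_i + N) \, dx^i = \sum_i J_i \, dx^i + dq \text{.} \]

If $G(t, \tau)$ is smooth and periodic in $\tau$ with mean zero, then an integration by parts gives $\int_0^t G(t', t' / \epsilon^2) \, dt' = O(\epsilon^2)$.
Integrating \eqref{expansion}, we conclude that
\[ \bar{\zeta}_t = \zeta_1 + \int_0^t \Big( \tfrac{1}{2} \dv \partial_t \gamma^0 + \sum_i J_i \, dx^i \Big) dt' + O(\epsilon) = \zeta^0_t + O(\epsilon) \text{.} \qedhere \]
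\end{proof}

\subsection{Proof of Lemma \ref{lem.cones}}

There are three small parameters, chosen in the order $\epsilon$, $\delta$, $\vartheta$.

\subsubsection{Step 1: Removing the Shear}

By \eqref{W.boost}, the given cone has a geodesic foliation for which $\mc{W} > 0$ on $S$.
Let $\tilde{\gamma}_v$ be the metrics of its leaves.
For small $v_0$, choose a smooth function $\varsigma$, with $0 \leq \varsigma' \leq 1$, that equals $v$ near $0$ and is constant for $v \geq v_0$.
Solve \eqref{eq.theta}--\eqref{eq.h} from $S$, with $\kappa = 0$ and with the conformal classes of $\tilde{\gamma}_{\varsigma(v)}$.
Transport the $\hat{\gamma}^{(j)}$ from $S$ as well.
The new series agrees with the given one near $S$, and it is shear-free for $v \geq v_0$.

The shear is $O(1)$, independently of $v_0$.
Hence, on $[0, 3 v_0]$, the quantities $\gamma$, $\zeta$, $\theta$ are within $O(v_0)$ of their initial values.
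For small $v_0$, we thus have $\theta > 0$ and $\mc{W} > 0$, and \eqref{h.positive} gives $h > 0$ for $v > 0$.

Let $S_1$ be the section $v = 2 v_0$, with data $(\gamma_1, \zeta_1, \theta_1, h_1)$ and area $4 \pi r_0^2$.
We fix $v_0$ so small that $m_0 := r_0 / 2 < m$.

\subsubsection{Step 2: The Free Data}

We construct the next piece of the cone on a new interval $v \in [0, 4]$.
Fix $\epsilon$; \emph{in Steps 2--4, constants may depend on $\epsilon$.}

On $[2, 3]$, let $(\bar{\gamma}, \bar{\zeta}, q)$ be given by Lemma \ref{lem.loops}, with $t = v - 2$.
Extend these to be constant in $v$ on $[0, 2]$ and on $[3, 4]$.
We then modify $\bar{\gamma}$ on $[0, 1]$ by a weak pulse,
\[ \bar{\gamma} = \gamma_1 \Big( \exp \Big( \delta \sqrt{\theta_1} \sum_l \varphi_l(v) e_l \Big) \cdot, \cdot \Big) \text{.} \]
Here the $e_l$ satisfy \eqref{frames} for $\gamma_1$, and the $\varphi_l \in C^\infty_c(0, 1)$ have disjoint supports and $\int (\varphi_l')^2 = 4$.
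The area form of $\bar{\gamma}$ is still independent of $v$.
The function $Q = \frac{1}{4} |\partial_v \bar{\gamma}|^2_{\bar{\gamma}}$ satisfies
\begin{equation} \label{pulse} Q = O(\delta^2) \ \text{ on } [0, 1] \text{,} \qquad \int_0^1 Q \, dv = \delta^2 \theta_1 \text{.} \end{equation}
Finally, choose $0 \leq \beta \in C^\infty_c(1, 4)$, equal to $1$ on $[2, 3]$, and set
\[ \kappa = \delta^{-3} \beta(v) + q \text{.} \]

\subsubsection{Step 3: The Expansion}

We solve \eqref{eq.theta}, with $|\hat{\chi}|^2 = Q$, backwards from the constant value $\theta |_{v = 4} = \vartheta \geq 0$.
Equivalently,
\begin{equation} \label{backward} \theta(v) = \vartheta e^{-\int_v^4 \kappa} + \int_v^4 e^{-\int_v^w \kappa} \left( Q + \tfrac{1}{2} \theta^2 \right)(w) \, dw \text{.} \end{equation}

First let $\vartheta = 0$, so that $\theta = 0$ on $[3, 4]$.
On $[2, 3]$, the kernel in \eqref{backward} is $e^{-(w - v) / \delta^3} O(1)$.
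Hence $\sup \| \theta \|_{C^k} \lesssim \delta^3 (1 + \sup \| \theta \|_{C^k}^2)$, and a continuity argument gives $\theta = O(\delta^3)$.
This bound persists on $[1, 2]$, where $Q = 0$ and $\kappa$ is a nonnegative function of $v$ alone.
On $[0, 1]$ we have $\kappa = 0$, so \eqref{pulse} yields
\begin{equation} \label{theta.est} \theta = O(\delta^2) \text{,} \qquad \theta |_{v = 0} = \delta^2 \theta_1 + O(\delta^3) \text{.} \end{equation}

For fixed $\delta$, the solution depends smoothly on $\vartheta$.
So \eqref{theta.est} remains true for all sufficiently small $\vartheta \geq 0$, with the first estimate holding on all of $[0, 4]$.
When $\vartheta > 0$, \eqref{backward} shows that $\theta > 0$ everywhere.
We set
\[ \Phi = \exp \Big( \tfrac{1}{2} \int_0^v \theta \Big) = 1 + O(\delta^2) \text{,} \qquad \gamma = \Phi^2 \bar{\gamma} \text{.} \]

\subsubsection{Step 4: The Matching Distortion}

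At $v = 0$, the metric is $\gamma_1$, but the expansion is not $\theta_1$.
Define the distortion function
\[ f = \log \frac{\theta |_{v = 0}}{\theta_1} = 2 \log \delta + O(\delta) \text{.} \]
In particular, $df = O(\delta)$.
Apply Lemma \ref{lem.distortion} at $S_1$ with this $f$.
The data on $S_1$ become $(\gamma_1, \zeta_1 - df, \theta |_{v = 0}, e^{-f} h_1)$.
We take these, together with the rescaled $\hat{\gamma}^{(j)}$, as initial values for \eqref{eq.zeta}, \eqref{eq.h}, and the system of Lemma \ref{lem.taylor} on $[0, 4]$.
Near the junction, both pieces are shear-free and have $\kappa = 0$.
By uniqueness for these equations, they join smoothly.

Equation \eqref{eq.zeta} reads
\[ \partial_v (\Phi^2 \zeta) = \Phi^2 \left( \dv \hat{\chi} - \tfrac{1}{2} d\theta - dq \right) \text{,} \]
since the large term in $\kappa$ depends only on $v$.
The right-hand side is $O(\delta)$ outside $[2, 3]$.
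On $[2, 3]$, it differs from the right-hand side of \eqref{kinematic} by $O(\delta^2)$.
Consequently,
\[ \zeta = \bar{\zeta} + O(\delta) \qquad \text{on } [0, 4] \text{.} \]
Likewise, $\gamma$ is within $O(\delta)$ of the path of Lemma \ref{lem.loops}, extended as in Step 2.
Hence $\mc{W} > 0$ on $[0, 4]$ for small $\delta$, and $h > 0$ by \eqref{h.positive}.
For $\vartheta > 0$, all sections are therefore untrapped.

\subsubsection{Step 5: The Final Distortion}

With $\epsilon$ and $\delta$ fixed, everything above depends continuously on $\vartheta$, up to and including $\vartheta = 0$.
By Lemma \ref{lem.taylor}, each $\gamma^{(j)}$ at $v = 4$ remains bounded as $\vartheta \searrow 0$.

Apply Lemma \ref{lem.distortion} at $v = 4$, with the constant distortion $e^f = 2 / (r_0 \vartheta)$.
This leaves $\gamma$ and $\zeta$ unchanged, makes $\theta = 2 / r_0$, and multiplies $\gamma^{(j)}$ by $(r_0 \vartheta / 2)^j$.
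Choose $\epsilon_n \to 0$, then $\delta_n$ small depending on $\epsilon_n$, and then $\vartheta_n > 0$ small depending on both.
On the last section, we can thus arrange that
\begin{equation} \label{end.state} \gamma = r_0^2 \Phi_n^2 \mathring{\gamma} \text{,} \quad \Phi_n \to 1 \text{,} \qquad \zeta \to 0 \text{,} \qquad \gamma^{(j)} \to 0 \quad \text{for all } j \geq 1 \text{.} \end{equation}

Denote the metric and torsion of this section by $(\gamma_*, \zeta_*)$.
We continue the cone for all time with $\hat{\chi} = 0$ and $\kappa = 0$.
In terms of the affine parameter $r \geq r_0$,
\[ \gamma = \frac{r^2}{r_0^2} \gamma_* \text{,} \qquad \theta = \frac{2}{r} \text{,} \qquad \zeta = \frac{r_0^2}{r^2} \zeta_* \text{,} \]
\[ \frac{r^2}{r_0^2} \mc{W} = K_{\gamma_*} + \frac{r_0^2}{r^2} \dv_{\gamma_*} \zeta_* - \frac{r_0^4}{r^4} |\zeta_*|^2_{\gamma_*} \text{.} \]
By \eqref{end.state}, the last expression is positive for all $r$ once $n$ is large.
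So $h$ stays positive, and (1)--(3) are proved.

For (4), consider the outgoing cone from a round section of the past horizon of the Schwarzschild spacetime with $2 m_0 = r_0$.
The metrics along that horizon are constant, so all $\gamma^{(j)}$ vanish on the section.
Its data are thus exactly the limits in \eqref{end.state}, and (4) follows from Lemma \ref{lem.taylor}. \qed

\section{Passage to Infinity} \label{sect.infinity}

\subsection{Round Cuts and the Bondi Energy}

We prove Theorem \ref{thm.bondi}.
Extend $\mc{B}$ to a vacuum series on a short interval, and apply Lemma \ref{lem.cones}.
Each resulting cone bounds a vacuum spacetime, by the theorem of \cite{luk} applied to the future of $S$.

The sections of constant $r$ need not become round.
As in \cite{as}, we correct this by the distortion function $-\log \Phi_n$, that is, we pass to the affine parameter $\bar{r} = \Phi_n r$.
The new cuts have the metrics $\bar{r}^2 \mathring{\gamma}$.
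In this foliation, $\theta = 2 / \bar{r}$, and \eqref{eq.zeta} gives $\zeta = \bar{r}^{-2} Z_n$ for a $1$-form $Z_n$ on $\Sph^2$.
Since $\Phi_n \to 1$, the data of the cut $\bar{r} = 2 r_0$ converge to their Schwarzschild values.
In particular, $Z_n \to 0$, and the Hawking mass of this cut tends to $m_0$.

By \eqref{eq.h} and the Gauss--Bonnet theorem,
\[ m_{\rm H} = \frac{\bar{r}}{2} - \frac{1}{16 \pi} \int h \, dV_\gamma \text{,} \qquad \frac{d m_{\rm H}}{d \bar{r}} = \frac{1}{8 \pi \bar{r}^4} \int |Z_n|^2_{\mathring{\gamma}} \, dV_{\mathring{\gamma}} \text{.} \]
The Bondi energy therefore exists, and it equals
\[ m_{\rm H} |_{\bar{r} = 2 r_0} + \frac{1}{24 \pi (2 r_0)^3} \int |Z_n|^2_{\mathring{\gamma}} \, dV_{\mathring{\gamma}} \text{.} \]
This tends to $m_0 < m$ as $n \to \infty$. \qed

\subsection{Cauchy Data}

We now prove Theorem \ref{thm.region}.
Apply Lemma \ref{lem.cones} to the outgoing null hypersurface of $S$.
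We will choose a large radius $R$, then a large $n$, and then a small $\eta$.

\subsubsection{Step 1: The Gluing Radius}

Consider static Schwarzschild data of mass $m_0$ on $A_R$, and Boyer--Lindquist Kerr data with parameters $(m, a)$ on $A_{32R}$.
Rescale both by $(g, k)(x) \mapsto (g(Rx), R k(Rx))$.
Each then differs from flat data by a spherically symmetric mass term of size $R^{-1}$ and a remainder $O(R^{-2})$.
Hence
\[ \Delta \mathbf{E} = 8 \pi (m - m_0) R^{-1} + O(R^{-2}) \text{,} \]
while the left-hand side of the displayed hypothesis in Theorem \ref{thm.mot} is $O(R^{-2})$.

We fix $R$ so large that the hypotheses of Theorem \ref{thm.mot} hold, and that its conclusion forces the coordinate spheres to be untrapped.
The latter is possible since $H^4 \times H^3$ embeds in $C^2 \times C^1$.
We also require the Kerr coordinate spheres beyond radius $32 R$ to be untrapped.
These properties persist under small smooth perturbations of the inner data.

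\subsubsection{Step 2: The Spacetime}

Truncate the cones at $r = 3R$, and apply Theorem \ref{thm.civp} with $I' = \{ R/4 \leq r \leq 3R \}$.
Let $v_R$ be the value of $v$ at which $r = R/2$.
In Schwarzschild, the static slice through this section is a graph $\varrho = \sigma_{\rm S}(v)$, with
\[ \sigma_{\rm S}(v_R) = 0 \text{,} \qquad \sigma_{\rm S}'(v_R) > 0 \text{.} \]
Its part with $R/2 \leq |x| \leq 2R$ lies in a compact subset of $\{ v \in I', \ \varrho \geq 0 \}$.

By part (2) of Theorem \ref{thm.civp}, we can fix $n$ so that the following hold for the $n$-th metric.
This graph is spacelike, its spheres are untrapped, and the data induced on $A_R$ are an allowed perturbation in Step 1.
The same is then true of all sufficiently nearby graphs.
The metric is also defined on a thin slab $0 \leq \varrho \leq \varrho_0$ along the whole truncated cone.

\subsubsection{Step 3: The Slice}

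In the original spacetime, $\Omega$ is near $S$ a graph $\varrho = \sigma_\Omega(v, x)$, $v \leq 0$, with $\sigma_\Omega(0, \cdot) = 0$ and $\partial_v \sigma_\Omega > 0$.
Extend $\sigma_\Omega$ smoothly to small $v > 0$.

For a graph $\varrho = \sigma(v, x)$ in the slab, \eqref{gaussian} shows that the conormal has squared norm
\begin{equation} \label{conormal} - F + |b + \nabla \sigma|^2 - 2 \partial_v \sigma \leq N \left( \sigma + |\nabla \sigma|^2 \right) - 2 \partial_v \sigma \text{,} \end{equation}
for some constant $N$, because $F$ and $b$ vanish on $C$.
Take a partition of unity $\beta_1, \beta_2, \beta_3$ in $v$.
We require that $\beta_1 = 1$ near $0$ and $\beta_1 = 0$ for $v \geq \eta$, while $\beta_3 = 0$ for $v \leq v_R$ and $\beta_3 = 1$ for $v \geq v_R + \eta$.
Define $\sigma$ by
\[ \sigma(0, \cdot) = 0 \text{,} \qquad \partial_v \sigma = \beta_1 \partial_v \sigma_\Omega + \beta_2 \eta^{1/2} e^{Nv} + \beta_3 \sigma_{\rm S}' \text{.} \]
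For small $\eta$, we have on $[0, v_R + \eta]$ that
\[ \partial_v \sigma \geq \eta^{1/2} e^{Nv} \text{,} \qquad 0 \leq \sigma \leq N^{-1} \eta^{1/2} e^{Nv} + O(\eta) \text{,} \qquad \nabla \sigma = O(\eta) \text{.} \]
Thus \eqref{conormal} is negative, and this part of the graph is spacelike.
Its spheres $v = \mathrm{const}$ are within $O(\eta^{1/2})$ of the sections of $C$, so they are untrapped.
For $v \geq v_R + \eta$, we have $\sigma = \sigma_{\rm S} + O(\eta^{1/2})$, and Step 2 applies.

The new metric and the original one have the same Taylor series at $S$, and $\sigma = \sigma_\Omega$ near $v = 0$.
Hence the data induced on the graph extend those on $\Omega$ smoothly.
Finally, Theorem \ref{thm.mot} joins the annulus $A_R$ to the Kerr end, and the coordinate spheres continue the untrapped foliation. \qed

\section{Leaving the Horizon} \label{sect.horizon}

We prove Lemma \ref{lem.collar}.
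Reversing time if necessary, we assume $h = 0$ and $\theta \geq 0$.

\subsection{The Strictly Stable Case}

Extend $\mc{B}$ to shear-free vacuum null data on a short interval, with all $\hat{\gamma}^{(j)} = 0$ on $S$.
By Theorem \ref{thm.civp}, we obtain a vacuum spacetime in which $\hat{\chi} = \hat{\ul{\chi}} = 0$ on $S$.

Let $\psi_1$ and $\psi_2$ be positive principal eigenfunctions of $\mc{L}_\zeta$ and $\mc{L}_{-\zeta}$.
Move $S$ with the outward spacelike velocity $\psi_1 L - \psi_2 \ul{L}$.
By \eqref{eq.h} and \eqref{W.boost}, the component $\psi_1 L$ changes $h$ at the rate $2 \mc{L}_\zeta \psi_1$.
The component $-\psi_2 \ul{L}$ does not change $h$ to first order, by the Raychaudhuri equation and $\ul{\chi} = 0$.
The same argument, with time reversed, applies to $\theta$ at its zeros.
Thus,
\[ \partial_t h = 2 \lambda \psi_1 > 0 \ \text{ on } S \text{,} \qquad \partial_t \theta = 2 \lambda \psi_2 > 0 \ \text{ where } \theta = 0 \text{.} \]
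By compactness, $S_t$ is untrapped for small $t > 0$.
Its principal eigenvalue is positive by continuity.

\begin{remark}
If $\theta > 0$, or if $\zeta = 0$, we may take $\psi_2 = \psi_1$.
The extension then induces a prescribed representative of $\mc{B}$, and not only its class under boosts.
\end{remark}

\subsection{The Marginally Stable Case}

Now $\lambda = 0$ and $\theta > 0$.
We boost so that $\mc{W} = 0$ on $S$.

\begin{lemma} \label{lem.degenerate}
One can choose $\hat{\chi}$ and $\kappa$ on $S$ so that, by \eqref{eq.zeta}, $\partial_v \mc{W}$ equals a positive constant $c$ on $S$.
\end{lemma}

\begin{proof}
See Appendix \ref{app.degenerate}.
\end{proof}

Take vacuum null data with these values, set $\hat{\gamma}^{(j)} = 0$ on $S$, and apply Theorem \ref{thm.civp}.
We extend $h$ and $\mc{W}$ off $C$ as the quantities of the coordinate spheres in \eqref{gaussian}, with $\ul{L} = -2 \partial_\varrho$.
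By \eqref{eq.h}, we have $h = c v^2 + O(v^3)$ on $C$.
Since $\partial_\varrho \gamma = 0$ on $S$, the Raychaudhuri equation in the direction $\partial_\varrho$ gives
\[ \partial_\varrho h = - \tfrac{1}{2} |\partial_\varrho \gamma|^2 = O(v^2 + \varrho^2) \text{.} \]

Let $S_t = \{ v = t, \ \varrho = s t \}$, where $s > 0$ is a constant.
On $S_t$,
\[ h = c t^2 + O(t^3) \text{,} \qquad \mc{W} = t \left( c + s \, \partial_\varrho \mc{W} |_S \right) + O(t^2) \text{.} \]
If $s$ is small, both are positive for small $t > 0$, and so is $\theta$.
Thus $S_t$ is untrapped and has $\lambda > 0$.
By \eqref{conormal}, the hypersurface swept out is spacelike for small $t$.
This completes the proof of Lemma \ref{lem.collar}. \qed

\appendix

\section{The Characteristic Problem} \label{app.civp}

\subsection{Proof of Lemma \ref{lem.taylor}}

This argument goes back at least to \cite{moncrief_isenberg}.
For the metric \eqref{gaussian},
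\begin{align*}
\operatorname{Ric}_{\varrho \varrho} &= - \tfrac{1}{2} \trace \partial_\varrho^2 \gamma + \dots \text{,} & \operatorname{Ric}_{\varrho A} &= \tfrac{1}{2} \partial_\varrho^2 b_A + \dots \text{,} \\
\operatorname{Ric}_{\varrho v} &= \tfrac{1}{2} \partial_\varrho^2 F + \dots \text{,} & \operatorname{Ric}_{AB} &= - \partial_v \partial_\varrho \gamma_{AB} + \dots \text{.}
\end{align*}
Any omitted term containing a second $\varrho$-derivative has a factor of $F$ or $b$, and these vanish on $C$.
In the last expression, the same is true of omitted terms that contain a tangential derivative of $\partial_\varrho \gamma$, or that are quadratic in $\partial_\varrho \gamma$.

For $j \geq 2$, apply $\partial_\varrho^{j - 2}$ to the first three equations and set $\varrho = 0$.
This expresses $\trace \gamma^{(j)}$, $\partial_\varrho^j b$, and $\partial_\varrho^j F$ through Taylor coefficients of lower order and their tangential derivatives.
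For $j \geq 1$, apply $\partial_\varrho^{j - 1}$ to the last equation and take the trace-free part.
This gives a linear ordinary differential equation for $\hat{\gamma}^{(j)}$ along the generators, whose coefficients and source are already known.
The lemma follows by induction. \qed

\subsection{Derivation of Theorem \ref{thm.civp}}

By Borel's lemma, there are metrics $\tilde{\gamma}(\varrho)$ on the hypersurface $v = \max I$ with the Taylor coefficients $\gamma^{(j)}$.
They solve the Raychaudhuri equation $\operatorname{Ric}_{\varrho \varrho} = 0$ to infinite order at $\varrho = 0$.
We solve this equation exactly by a conformal factor, which then differs from $1$ only to infinite order.

We now have smooth vacuum data on two transverse null hypersurfaces.
The theorem of \cite{luk} states that such data have a smooth vacuum development in a one-sided neighborhood of the entire initial hypersurfaces.
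We apply it towards the past.
By Lemma \ref{lem.taylor}, the development has the prescribed series, which proves (1).

For (2), recall that the Borel map is a continuous surjection between Fr\'echet spaces, and hence open.
So the data on $v = \max I$ can be chosen to converge to the Schwarzschild data on any fixed $\varrho$-interval.
Rendall's method \cite{rendall} converts the characteristic problem into an ordinary Cauchy problem for the reduced Einstein equations, with a smooth source built from the Taylor series along the two hypersurfaces.
Here, the corresponding approximate solutions converge to the Schwarzschild metric, and the sources converge to zero.
Cauchy stability gives existence and convergence on compact subsets of the Schwarzschild domain of dependence.
By uniqueness, these solutions agree with those of (1) near $C$. \qed

\section{Proof of Lemma \ref{lem.degenerate}} \label{app.degenerate}

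Let $\Gamma > 0$ solve $\mc{L}_{-\zeta} \Gamma = 0$.
Since $\mc{W} = 0$, this says that
\[ X = d\Gamma + 2 \Gamma \zeta \]
is divergence-free.
By \eqref{eq.zeta}, the contribution of $\kappa$ to $\partial_v \mc{W}$ is $-\Delta \kappa + 2 \zeta \cdot \nabla \kappa = \mc{L}_\zeta \kappa$.
By the Fredholm alternative, it therefore suffices to choose $\hat{\chi}$ so that
\[ \mc{I} := \int_S \Gamma \, \partial_v \mc{W} \, dV_\gamma > 0 \text{.} \]

Set $\Xi = \dv \hat{\chi} - \frac{1}{2} d\theta$.
We have
\[ \partial_v (K \, dV_\gamma) = \dv \Xi \, dV_\gamma \text{,} \qquad \partial_v (\gamma^{AB} dV_\gamma) = -2 \hat{\chi}^{AB} dV_\gamma \text{.} \]
Holding $\Gamma$ fixed, we differentiate
\[ \int \Gamma \mc{W} \, dV_\gamma = \int \left( \Gamma K - \langle d\Gamma + \Gamma \zeta, \zeta \rangle \right) dV_\gamma \text{.} \]
Using \eqref{eq.zeta} and $\dv X = 0$, we obtain
\[ \mc{I} = \int \left( - \langle X + d\Gamma, \Xi \rangle + 2 \hat{\chi}(d\Gamma + \Gamma \zeta, \zeta) + \theta \langle X, \zeta \rangle \right) dV_\gamma \text{.} \]
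Let $\xi = -\zeta - d \log \Gamma$.
Then $\mc{W}(\gamma, \xi) = 0$ by \eqref{W.boost}, and
\[ X + d\Gamma = -2 \Gamma \xi \text{,} \qquad d\Gamma + \Gamma \zeta = -\Gamma \xi \text{.} \]
An integration by parts gives
\[ \mc{I} = \int \left( -2 \Gamma \, \hat{\chi} \cdot T + \mc{A} \, \theta \right) dV_\gamma \text{,} \qquad \mc{A} = - \tfrac{1}{2} \Delta \Gamma + \langle X, \zeta \rangle \text{,} \]
where $T$ is the trace-free part of $\sym \nabla \xi - \xi \otimes \xi$.
If $T$ is not identically zero, we take $\hat{\chi}$ to be a large negative multiple of $T$.

Suppose instead that $T = 0$.
Together with $\mc{W}(\gamma, \xi) = 0$, this gives
\[ K \gamma + 2 \sym \nabla \xi - 2 \xi \otimes \xi = 0 \text{,} \]
which is the equation of a vacuum extremal horizon.
Dunajski and Lucietti \cite{dl} proved that its only solutions on $\Sph^2$ are the extremal Kerr horizons.
Thus, after scaling, there are coordinates $x \in [-1, 1]$ and $\phi$ in which
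\[ \gamma = \frac{dx^2}{p} + p \, d\phi^2 \text{,} \qquad \xi = \frac{ - x \, dx + p \, d\phi }{1 + x^2} \text{,} \qquad p = \frac{2 (1 - x^2)}{1 + x^2} \text{.} \]

We have $\dv (d\Gamma + 2 \Gamma \xi) = - \dv X = 0$, so $\Gamma$ spans the kernel of $\mc{L}_{-\xi}$.
The function $1 + x^2$ solves the same equation, so we may take $\Gamma = 1 + x^2$.
Then $X = -2 p \, d\phi$, and
\[ \mc{A} = - (x p)' + \frac{2 p}{1 + x^2} = 2 \text{.} \]
Hence $\mc{I} = 2 \int \theta \, dV_\gamma > 0$. \qed

\begin{thebibliography}{99}

\bibitem{alexakis} S.~Alexakis, \emph{The Penrose inequality on perturbations of the Schwarzschild exterior}, arXiv:1506.06400.

\bibitem{as} S.~Alexakis and A.~Shao, \emph{Bounds on the Bondi energy by a flux of curvature}, J. Eur. Math. Soc. \textbf{18} (2016).

\bibitem{akms} L.~Andersson, M.~Khuri, M.~Mars, and W.~Simon, \emph{Spacetime Bartnik mass positivity and temporal monotonicity for black holes}, arXiv:2606.07781.

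\bibitem{ams} L.~Andersson, M.~Mars, and W.~Simon, \emph{Stability of marginally outer trapped surfaces and existence of marginally outer trapped tubes}, Adv. Theor. Math. Phys. \textbf{12} (2008).

\bibitem{acr} S.~Aretakis, S.~Czimek, and I.~Rodnianski, \emph{The characteristic gluing problem for the Einstein equations and applications}, Duke Math. J. (2025).

\bibitem{bartnik} R.~Bartnik, \emph{New definition of quasilocal mass}, Phys. Rev. Lett. \textbf{62} (1989).

\bibitem{bray} H.~Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. \textbf{59} (2001).

\bibitem{ccmm} A.~Cabrera Pacheco, C.~Cederbaum, S.~McCormick, and P.~Miao, \emph{Asymptotically flat extensions of CMC Bartnik data}, Class. Quantum Grav. \textbf{34} (2017).

\bibitem{cp_miao} A.~Cabrera Pacheco and P.~Miao, \emph{Higher dimensional black hole initial data with prescribed boundary metric}, Math. Res. Lett. \textbf{25} (2018).

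\bibitem{chau_martens} A.~Chau and A.~Martens, \emph{Exterior Schwarzschild initial data for degenerate apparent horizons}, arXiv preprint (2020).

\bibitem{christodoulou} D.~Christodoulou, \emph{Reversible and irreversible transformations in black-hole physics}, Phys. Rev. Lett. \textbf{25} (1970).

\bibitem{czimek} S.~Czimek, \emph{Characteristic gluing to extremal Kerr horizons and the third law of black hole thermodynamics in vacuum}, arXiv:2610.35836.

\bibitem{cr} S.~Czimek and I.~Rodnianski, \emph{Obstruction-free gluing for the Einstein equations}, arXiv:2210.09663.

\bibitem{dl} M.~Dunajski and J.~Lucietti, \emph{Intrinsic rigidity of extremal horizons}, arXiv:2306.17512.

\bibitem{ekm} A.~Ellithy, V.~Kakkat, and S.~McCormick, \emph{DEC fill-ins, the Bartnik--Bray inner mass, and positive mass theorems with untrapped boundary}, arXiv:2611.33076.

\bibitem{hawking_hartle} S.~Hawking and J.~Hartle, \emph{Energy and angular momentum flow into a black hole}, Comm. Math. Phys. \textbf{27} (1972).

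\bibitem{huang_lee} L.-H.~Huang and D.~Lee, \emph{Bartnik mass minimizing initial data sets and improvability of the dominant energy scalar}, arXiv:2007.00593.

\bibitem{hi} G.~Huisken and T.~Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001).

\bibitem{ku} C.~Kehle and R.~Unger, \emph{Event horizon gluing and black hole formation in vacuum: the very slowly rotating case}, arXiv:2304.08455.

\bibitem{luk} J.~Luk, \emph{On the local existence for the characteristic initial value problem in general relativity}, Int. Math. Res. Not. (2012).

\bibitem{ms} C.~Mantoulidis and R.~Schoen, \emph{On the Bartnik mass of apparent horizons}, Class. Quantum Grav. \textbf{32} (2015).

\bibitem{mot} Y.~Mao, S.-J.~Oh, and Z.~Tao, \emph{Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties}, arXiv:2308.13031.

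\bibitem{mars_soria} M.~Mars and A.~Soria, \emph{On the Penrose inequality along null hypersurfaces}, arXiv:1511.06242.

\bibitem{mccormick} S.~McCormick, \emph{An overview of Bartnik's quasi-local mass}, Beijing J. Pure Appl. Math. (2024).

\bibitem{moncrief_isenberg} V.~Moncrief and J.~Isenberg, \emph{Symmetries of cosmological Cauchy horizons}, Comm. Math. Phys. \textbf{89} (1983).

\bibitem{moser} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965).

\bibitem{openai} OpenAI, \emph{The spacetime Penrose inequality and enclosing area}, preprint (September 2026), github.com/openai/math.

\bibitem{rendall} A.~Rendall, \emph{Reduction of the characteristic initial value problem to the Cauchy problem and its applications to the Einstein equations}, Proc. Roy. Soc. London A \textbf{427} (1990).

\bibitem{roesch} H.~Roesch, \emph{Proof of a null Penrose conjecture using a new quasi-local mass}, arXiv:1609.02875.

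\bibitem{sauter} J.~Sauter, \emph{Foliations of null hypersurfaces and the Penrose inequality}, Ph.D. thesis, ETH Z\"urich (2008).

\bibitem{sussmann_liu} H.~Sussmann and W.~Liu, \emph{Limits of highly oscillatory controls and the approximation of general paths by admissible trajectories}, Proc. 30th IEEE Conference on Decision and Control (1991).

\bibitem{szabados} L.~Szabados, \emph{Quasi-local energy-momentum and angular momentum in general relativity}, Living Rev. Relativ. \textbf{12} (2009).

\end{thebibliography}

\end{document}
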